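\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Novikov--Shubin Invariants of Two Commuting Free Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every matrix of polynomials in the tensor product of two families of free semicircular variables, or of free Haar unitaries, has positive Novikov--Shubin invariant. Thus the positivity conjecture of Lott and L\"uck holds for every group that virtually embeds in a product of two free groups, and the small singular values of every non-commutative Jacobian obey a power law bound. In place of algebraicity, which fails in this setting, we use a dichotomy. An irreducible tuple of matrices over the free skew field either satisfies a polynomial identity or, after a change of norm, expands subspaces of a free group factor uniformly at all scales.
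\end{abstract}

\maketitle

\section{Introduction}

A problem shared by free probability and the theory of $L^2$-invariants is to decide how much spectral mass a matrix of non-commutative polynomials can place near a point. For one free family the answer is known, by the work of Linnell \cite{Li} and Sauer \cite{Sa} for Haar unitaries and of Shlyakhtenko and Skoufranis \cite{SS} for semicircular variables. Kernels have integer dimension and Cauchy transforms are algebraic, so the remaining mass near a point obeys a power law.

Many natural operators involve two commuting free families. Examples are the Jacobian of a polynomial map, which governs changes of variables in free entropy, and the Laplacians of a covering with deck group $\mathbb{F}_n\times\mathbb{F}_m$. The integrality theorem of \cite{SS} covers these operators. Algebraicity does not: over a product of free groups, moment sequences need not even be P-recursive \cite{GP}. We show that a power law bound holds nevertheless.

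By a \emph{standard family} we mean a finite tuple of at least two free standard semicircular variables, or of at least two free Haar unitaries.

\begin{thm}\label{main}
Let $\mathcal{A}$ and $\mathcal{B}$ be the $*$-algebras generated by two standard families, and let $T$ be a matrix over $\mathcal{A}\otimes\mathcal{B}$. Then
\begin{enumerate}
\item the von Neumann dimension of $\ker T$ is an integer, and
\item there are $C,\alpha>0$ such that $\Tr 1_{(0,\epsilon]}(|T|)\le C\epsilon^\alpha$ for all $\epsilon>0$.
\end{enumerate}
Moreover,
\begin{enumerate}\setcounter{enumi}{2}
\item every element of the division closure of $\mathcal{A}\otimes\mathcal{B}$ in the affiliated operators belongs to $L^p$ for some $p>0$.
\end{enumerate}
Finally, if $T$ is self-adjoint, then
\begin{enumerate}\setcounter{enumi}{3}
\item the non-atomic part of its spectral measure has positive lower local dimension at every point, and vanishes on all Borel sets of Hausdorff dimension zero.
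\end{enumerate}
\end{thm}

Part (1) is \cite[Corollary 3.6]{SS}. Our main result is part (2), which says that the Novikov--Shubin invariant of $T$ is positive. Parts (3) and (4) are consequences.

Lott and L\"uck \cite{LL} conjectured that the Novikov--Shubin invariants of coverings of compact manifolds are positive. Positivity holds for all matrices over virtually abelian groups (see \cite{Lu2}) and over virtually free groups \cite{Sa}. It fails over certain wreath products \cite{Gr,KV}. For general matrices over $\mathbb{F}_n\times\mathbb{F}_m$, the earlier bounds known to us are logarithmic in $\epsilon$; see \cite{ES}, and see \cite{Bo} for recent bounds of that type and an account of the problem.

\begin{cor}\label{groups}
Suppose that a finite index subgroup of $G$ embeds in a product of two free groups. Then every matrix over $\C G$ has positive Novikov--Shubin invariant. In particular, all Novikov--Shubin invariants of a $G$-covering of a finite CW-complex are positive.
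\end{cor}

Indeed, passing to a finite index subgroup turns a matrix over $\C G$ into a larger matrix with the same normalized spectral measure, and embeddings of groups preserve spectral measures. The corollary includes incoherent groups, and fibre products such as Mihailova's.

For polynomials $P=(P_1,\dots,P_k)$ in $n$ free semicircular variables, it was shown in \cite{SS} that the Jacobian $JP=[\partial_jP_i]$ has integer rank. By Theorem \ref{main}, $|JP|$ has a finite negative moment on its support. This has the following meaning for random matrices.

\begin{cor}
Let $\nu_N(\epsilon)$ be the expected number of singular values in $[0,\epsilon]$, out of $nN^2$, of the differential of $P:M_N(\C)^n\to M_N(\C)^k$ at a tuple of independent normalized GUE matrices. There are $C,\alpha>0$ such that
\[
\limsup_{N\to\infty}N^{-2}\nu_N(\epsilon)\le n-\operatorname{rank}(JP)+C\epsilon^\alpha\qquad(\epsilon>0).
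\]
\end{cor}

This follows because the differential converges to $JP$ in $*$-moments.

Our proof begins by replacing $T$ with an irreducible pencil $L=\sum B_i\otimes y_i$. It is linear in one family $y$, and its coefficients are rational functions of the other family $z$. If the algebra attached to the coefficients satisfies a polynomial identity, then $L$ reduces to an operator $a\otimes1-1\otimes b$. Such operators are treated in Section \ref{sec:tame}. Otherwise the coefficients are expanding (Theorem \ref{expand}). On the other hand, the partial trace of an approximate kernel of $L$ is almost invariant under the coefficients (Lemma \ref{tight}). Therefore the partial trace of an approximate kernel of dimension $r$ has almost full rank above a threshold $r^C$. The same holds for the cokernel. These two partial traces are almost orthogonal, and this bounds $r$.

Several ingredients have antecedents. The orthogonality of kernel and cokernel goes back to \cite{MSW,ChS}. It is made quantitative in \cite{BM} and combined with shrunk subspaces in \cite{MSY}. Section \ref{sec:pencils} gives a version with arbitrary operator coefficients. That free variables maximize rank is the theme of \cite{ACSY}. The non-amenability of the free skew field is due to Elek \cite{El}, and its commutative subfields are determined in \cite{Vo}. Our use of free entropy dimension to differentiate an invariant projection is close in spirit to \cite{HKSY}.

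The exponent we obtain is not effective, and we do not control it uniformly for $T-\lambda$ as $\lambda$ varies. We also do not decide whether singular continuous spectrum can occur, or whether Theorem \ref{main}(2) holds for three commuting families.

\section{Tame Operators}\label{sec:tame}

This section fixes notation and establishes a first class of examples, which will be needed in Section \ref{sec:main}.

Every von Neumann algebra $\fN$ carries a faithful normal tracial state $\tau$. We write $\cU(\fN)$ for its algebra of affiliated operators and $\Tr$ for the non-normalized trace on matrices, and $\|T\|_2^2=\Tr T^*T$. Invertibility always refers to $\cU(\fN)$, so an injective square matrix is invertible. Put
\[
\rk_\theta T=\Tr 1_{(\theta,\infty)}(|T|),\qquad \rk T=\rk_0T.
\]
We use the standard singular value inequalities \cite{FK}. In particular, both $\rk_{\theta+\theta'}(S+T)$ and $\rk_{\theta\theta'}(ST)$ are at most $\rk_\theta S+\rk_{\theta'}T$, and $\Tr|\cdot|^p$ is subadditive for $0<p\le1$. The letter $C$ denotes constants that may change from line to line.

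\begin{defn}
A matrix $T$ over $\cU(\fN)$ is \emph{tame} if $\Tr|T|^p<\infty$ for some $p>0$. Equivalently, $\rk_tT=O(t^{-\alpha})$ as $t\to\infty$ for some $\alpha>0$.
\end{defn}

Sums, products and adjoints of tame matrices are tame.

Fix standard families $y=(y_1,\dots,y_n)$ and $z=(z_1,\dots,z_m)$, and put $y_0=1$. Let $\fM=W^*(z)$, which is a II$_1$ factor. Let $D$ and $D_y$ be the division closures of $\C\langle z\rangle$ and $\C\langle y\rangle$ in the affiliated operators. A \emph{point of size $k$} is a tuple of complex $k\times k$ matrices to be substituted for the variables. We recall three facts.

\begin{itemize}
\item[(F1)] A matrix built from the variables and from a ring of coefficients by sums, products and inversions can be written as $uP^{-1}v$. Here $u,v$ are scalar matrices, and $P$ is affine in the variables and invertible wherever the original expression is defined \cite{Co}.
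\item[(F2)] $D$ is the free skew field on $z$ \cite{Li,MSY}. Hence a rational identity in $D$ holds at every point where it is defined. Also, finitely many rational expressions that are defined in $D$ are defined at a Zariski generic point of every sufficiently divisible size \cite{Am,Co}.
\item[(F3)] Self-adjoint matrices of $*$-polynomials in $z$ have algebraic Cauchy transforms, and positive ones have positive Novikov--Shubin invariants \cite{Sa,SS}. By (F1), all matrices over $D$ are tame.
\end{itemize}

We say that $a\in M_s(D)$ \emph{has no eigenvalues} if $a-\lambda$ is invertible for all $\lambda\in\C$.

\begin{lem}\label{resolvent}
If $a\in M_s(D)$ has no eigenvalues, then for some $p\in(0,1)$,
\[
\sup_{\lambda\in\C}\Tr\big|(1+|\lambda|)(\lambda-a)^{-1}\big|^p<\infty.
\]
\end{lem}

\begin{proof}
Write $a=uP^{-1}v$. Then $(\lambda-a)^{-1}$ and $(1-\lambda a)^{-1}$ are corners of the inverses of
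\[
\begin{pmatrix}\lambda&u\\v&P\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&\lambda u\\v&P\end{pmatrix}.
\]
Let $Q_\lambda$ be either matrix, and put $g(\lambda,\eta)=\eta\Tr(\eta+Q_\lambda^*Q_\lambda)^{-1}$. It suffices to show that $\sup_{|\lambda|\le1}g(\lambda,\eta)=O(\eta^\alpha)$ for some $\alpha>0$.

The moments of $Q_\lambda^*Q_\lambda$ are polynomials in $\operatorname{Re}\lambda$ and $\operatorname{Im}\lambda$ over a countable field $\Bbbk\subset\mathbb{R}$. Choose $\lambda_0$ whose two coordinates are algebraically independent over $\Bbbk$. By (F3), the series $g(\lambda_0,\eta)$ in $\eta^{-1}$ satisfies a polynomial equation. Finding such an equation is a linear problem, so its coefficients can be taken in $\Bbbk[\operatorname{Re}\lambda_0,\operatorname{Im}\lambda_0]$. It then holds identically in $\lambda$.

Thus $g$ is real-analytic and algebraic on $\C\times(0,\infty)$, and so it is semialgebraic \cite[Section 8.1]{BCR}. Its supremum over the disc is a semialgebraic function of $\eta$ that tends to $0$ with $\eta$, by Dini's theorem. Such a function is $O(\eta^\alpha)$ for some $\alpha>0$.
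\end{proof}

The next proof uses Riemann sums of resolvents as approximate spectral idempotents. This idea is taken from Haagerup and Schultz \cite{HS2}.

\begin{thm}\label{sylvester}
If $a\in M_s(D_y)$ and $b\in M_{s'}(D)$ have no eigenvalues, then $a\otimes1-1\otimes b$ has a tame inverse.
\end{thm}

\begin{proof}
\emph{Step 1.} Let $\mu$ be the Brown measure of $a$, with total mass $s$. Its potential is $\ell(\lambda)=\Tr\log|a-\lambda|$, and $\int|t|^p\,d\mu<\infty$ for small $p$ \cite{HS1}. Lemma \ref{resolvent} gives
\[
\ell(\lambda')-\ell(\lambda)\le\Tr\log\big(1+|\lambda-\lambda'|\,|(a-\lambda)^{-1}|\big)\le C|\lambda-\lambda'|^p.
\]
Hence discs of radius $h$ have mass $O(h^p)$.

The function $c\mapsto|t-c|^2-|t'-c|^2$ is affine, with gradient of length $2|t-t'|$. Thus, for $0<\beta<p/2$,
\[
\int_{|c|\le1}\big||t-c|-|t'-c|\big|^{-\beta}\,dc\le C(2+|t|+|t'|)^\beta|t-t'|^{-\beta},
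\]
and the right side is $\mu\otimes\mu$-integrable. So there is a $c$ such that all annuli with centre $c$ and width $h$ have mass $O(h^{\beta/2})$. Subtract this $c$ from both $a$ and $b$. Using the moment bound for radii above $h^{-1/2}$, we obtain $\gamma\in(0,1)$ such that
\[
\mu\{\rho e^{-2h}\le|t|\le\rho e^{2h}\}\le Ch^\gamma\qquad(\rho>0,\ 0<h<1).
\]

\emph{Step 2.} Let $h$ be small, let $J=\lceil h^{-2}\rceil$, and put
\[
\varphi_\rho(t)=\frac{1}{1-(t/\rho)^J}=\frac1J\sum_{\lambda^J=\rho^J}\frac{\lambda}{\lambda-t},\qquad \varphi_0=0,\quad\varphi_\infty=1.
\]
Let $\nu_a,\nu_b$ be the distributions of $|a^J|^{1/J}$ and $|b^J|^{1/J}$ under $\Tr$. For every complex $\rho\neq0$ we have $\Tr|\varphi_\rho(a)|^p\le CJ$. By Jensen's inequality, $\Tr\log^+|\varphi_\rho(a)|=O(\log J)$. Therefore
\[
\Tr\log^+|(a/\rho)^J|=\Tr\log|1-(a/\rho)^J|+O(\log J).
\]
Averaging over $\arg\rho$ and dividing by $J$ gives, for $\rho>0$,
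\[
\int\log^+(t/\rho)\,d\nu_a(t)=\int\log^+|t/\rho|\,d\mu(t)+O(J^{-1}\log J).
\]
Take second differences in $\log\rho$ with step $2h$. By Step 1,
\begin{equation}\label{thin}
\nu_a[\rho e^{-h},\rho e^h]\le Ch^\gamma\qquad(\rho>0).
\end{equation}

\emph{Step 3.} Call an operator $S$ depending on $h$ \emph{moderate} if $\Tr|S|^p\le h^{-C}$, and \emph{negligible} if $\Tr|S|^p\le e^{-c/h}$, for some fixed $p,C,c>0$ and all small $h$. All these bounds will be uniform in the radii. Both classes are closed under sums of $h^{-O(1)}$ terms and under multiplication by moderate operators. The operators $\varphi_\rho(a)$ and $\varphi_\rho(b)$ are moderate.

Write $\varphi=\varphi_\rho(a)$ and $\varphi'=\varphi_{\rho'}(a)$, where $\rho,\rho'\in[0,\infty]$. We claim that
\begin{equation}\label{idem}
\varphi'(1-\varphi)=(\text{negligible})+\big(\text{rank at most }\nu_a[\rho e^{-h},\rho'e^h]\big),
\end{equation}
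and similarly for $b$. Use the polar decomposition to write $a^J=a_-+a_0+a_+$. Here $a_-$ is the part where $|a^J|^{1/J}<\rho e^{-h}$, and $a_+$ is the part of the remainder where $|a^J|^{1/J}>\rho'e^h$. Insert this into
\[
\varphi'(1-\varphi)=-\rho^{-J}\varphi'a^J\varphi.
\]
The term with $a_-$ is negligible, and the term with $a_0$ has the required rank. We have $a_+=a^Jga^J$ with $\|g\|\le(\rho'e^h)^{-J}$. So the last term equals $-\rho'^J(\varphi'-1)g(\varphi-1)$, which is negligible.

For $\rho'=\infty$ there is no $a_+$. For $\rho=0$ use $\varphi'=(1-ga^J)\varphi'+\rho'^Jg(\varphi'-1)$. The other endpoint cases are trivial.

\emph{Step 4.} Let $K=\lceil h^{-\gamma/2}\rceil$. Choose $0=\rho_0<\rho_1\le\dots\le\rho_K<\rho_{K+1}=\infty$ with $\nu_a(\rho_k,\rho_{k+1})\le s/K$. Put $e_k=\varphi_{\rho_{k+1}}-\varphi_{\rho_k}$, so that $\sum e_k=1$. For $e=\varphi'-\varphi$ we have
\[
e=\varphi'(1-\varphi)-\varphi(1-\varphi'),\qquad e-e^2=\varphi'(1-\varphi')+\varphi(1-\varphi)-2\varphi(1-\varphi').
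\]
By \eqref{thin} and \eqref{idem}, the following hold up to negligible terms. Each $e_k(a)$ has rank $O(h^{\gamma/2})$. Each $(e_k-e_k^2)(a)$ has rank $O(h^\gamma)$. Moreover, $\varphi(1-\varphi')=(\rho/\rho')^J\varphi'(1-\varphi)$, so $e_k(b)$ has rank at most $\nu_b[\rho_ke^{-h},\rho_{k+1}e^h]$.

We take the $\rho_k$ to be the $(K+1)$-quantiles of $\nu_a$. Then \eqref{thin} forces $\rho_{k+1}>e^{2h}\rho_k$ for small $h$. So the ranks of the $e_k(b)$ add up to at most $3s'$.

Suppressing tensor signs, we have
\[
1=\sum_k(e_k-e_k^2)(a)+\sum_ke_k(a)e_k(b)+\sum_ke_k(a)\big(e_k(a)-e_k(b)\big).
\]
By the resolvent identity and Lemma \ref{resolvent}, the last sum is a moderate multiple of $a-b$. Thus $1=S_1+S_2+S_3(a-b)$, where $S_1$ is negligible, $\rk S_2=O(h^{\gamma/2})$ and $S_3$ is moderate. Multiplying on the right by $1_{[0,\eta]}(|a-b|)$, we get
\[
\Tr1_{[0,\eta]}(|a-b|)\le\rk_{1/3}S_1+\rk S_2+\rk_{1/(3\eta)}S_3.
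\]
The right side is $O(h^{\gamma/2})$ when $\eta$ is a sufficiently large fixed power of $h$.
\end{proof}

\begin{cor}\label{curve}
Let $Q(\lambda)=\sum Q_k\lambda^k$ be a square matrix over $D_y[\lambda]$ such that $Q(\lambda_0)$ is invertible for some $\lambda_0\in\C$. If $t\in M_s(D)$ has no eigenvalues, then $\sum Q_k\otimes t^k$ has a tame inverse.
\end{cor}

\begin{proof}
Using the companion linearization and multiplying by an invertible matrix over $D_y$, we may assume that $Q(\lambda)=1-(\lambda-\lambda_0)a$. We must then invert $1\otimes b-a\otimes1$, where $b=(t-\lambda_0)^{-1}$ has no eigenvalues. The kernels of the matrices $a-\lambda$ are invariant $D_y$-subspaces. So $a$ is similar over $D_y$ to a block triangular matrix whose diagonal blocks are either scalar or without eigenvalues. Apply (F3) to blocks of the first kind and Theorem \ref{sylvester} to those of the second.
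\end{proof}

\section{Linear Pencils with Operator Coefficients}\label{sec:pencils}

Here only the family $y$ plays a role. Let $\fN$ be arbitrary, and let $\E:\fN\vt W^*(y)\to\fN$ be the conditional expectation, applied entrywise to matrices. A \emph{pencil} is an operator
\[
L=\sum_{i=0}^nB_i\otimes y_i,
\]
where the $B_i$ are matrices over $\cU(\fN)$. Rectangular matrices are padded with zeros when convenient.

\begin{lem}\label{orth}
Suppose that all $\|B_i\|\le1$, and let $k\ge1$ be an integer. There is a polynomial $q$ in $LL^*$ such that
\[
1_{\{0\}}(|L^*|)\le q\le1,\qquad q\ge\tfrac12\,1_{[0,1/k]}(|L^*|),
\]
and such that, for every $i$ and every matrix $\xi$ over $\fN\vt W^*(y)$,
\[
\|\E(q)B_i\xi\|_2\le C\big(k^{1/2}\|L\xi\|_2+k^{-1/2}\|\xi\|_2\big).
\]
The constant $C$ depends only on $n$.
\end{lem}

\begin{proof}
Expand a $*$-polynomial in $y$ with operator coefficients as $x=\sum x_w\otimes w$. The orthonormal basis $w$ consists of the reduced words in the unitary case and of the Wick products in the semicircular case. Let $d_j$ delete an initial letter $y_j$ from $w$, and send $w$ to zero if it does not begin with $y_j$. In both cases $d_j(xy_i)=d_j(x)y_i+\delta_{ij}\E(x)$ for $i,j\ge1$. Hence
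\begin{equation}\label{leibniz}
\E(x)B_j=d_j(xL)-d_j(x)L.
\end{equation}

We claim that
\begin{equation}\label{root}
\|d_j(x)\|\le\big(1+2\sqrt{l+1}\big)\|x\|\qquad\text{if }\deg x\le l.
\end{equation}
Let $x^-=\sum x_w\otimes w^-$, where $w^-$ is the purely annihilating part of $w$. For a reduced word, $w^-$ is the partial isometry on $\ell^2(\mathbb{F}_n)$ that removes an initial segment $w^{-1}$. For a Wick product, it is the corresponding product of annihilation operators $\ell_i^*$. For words of equal length the $w^-$ have orthogonal initial spaces. Summing over the lengths by Cauchy--Schwarz gives
\[
\|x^-\|^2\le(l+1)\Big\|\sum x_wx_w^*\Big\|\le(l+1)\|x\|^2,
\]
and the same bound holds for $x'^-$ whenever $x'$ is a subsum of $x$.

In the semicircular case the Wick formula gives $d_j(x)=\ell_j^*(x-x^-)$. In the unitary case let $x'=y_jd_j(x)$, and let $P_j$ project $\ell^2(\mathbb{F}_n)$ onto the words beginning with $y_j$. Then $x'-x'^-=P_j(x-x^-)$. This proves \eqref{root}.

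Let $R=2(n+1)\ge\|L\|$. Define a polynomial $f$ of degree $k-1$ by
\[
f(R^2\sin^2\theta)=\Big(\frac{\sin k\theta}{k\sin\theta}\Big)^2,
\]
and put $q=f(LL^*)$. It satisfies the stated order relations, and $\|qL\|\le R/k$. For $i\ge1$ the estimate now follows from \eqref{leibniz} and \eqref{root}. For $i=0$ use
\[
\E(q)B_0\xi=\E(q)L\xi-\sum_{j\ge1}y_j\E(q)B_j\xi.\qedhere
\]
\end{proof}

We use the von Neumann dimension of right $\cU(\fN)$-modules \cite[Chapter 8]{Lu1}. It is additive on exact sequences and continuous on directed unions. Finitely generated submodules of $\cU(\fN)^l$ correspond to projections in $M_l(\fN)$.

\begin{lem}\label{rank}
\begin{enumerate}
\item Let the $B_i$ be homomorphisms between two finitely generated projective $\cU(\fN)$-modules. Then their domain has a finitely generated submodule $V$ with
\[
\dim\ker L=\dim V-\dim\sum_iB_iV.
\]
\item Let $\Phi$ be a matrix rational expression in $y$ with coefficients in $\cU(\fN)$. If $\Phi$ is defined at a point $Y$ of size $k$, then it is defined at $y$, and $\rk\Phi(y)\ge k^{-1}\rk\Phi(Y)$.
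\end{enumerate}
\end{lem}

\begin{proof}
(1) Multiplying on the left by an invertible operator, we may assume that $\|B_i\|\le1$. Let $p$ be the kernel projection of $L$, let $e$ be the support of $\E(p)$, and let $f$ be the join of the ranges of the $B_ie$. Then $p\le e$. Let $q_0\le f$ project onto the orthogonal complement of the range of $Le$.

Apply Lemma \ref{orth} to $Le$ with $\xi=p$, and let $k\to\infty$. Since $q_0\le q$, we get $\E(q_0)B_ip=0$, and hence $\E(q_0)B_ie=0$, for all $i$. Therefore $q_0=0$ and $\Tr p=\Tr e-\Tr f$.

(2) For a pencil this follows from (1), since $L(Y)$ maps $V\otimes\C^k$ into $(\sum B_iV)\otimes\C^k$. In general, the rank of $uP^{-1}v$ is the rank of $\left(\begin{smallmatrix}0&u\\v&P\end{smallmatrix}\right)$ minus the size of $P$. Now use (F1) and induction on the number of inversions.
\end{proof}

The next lemma is an approximate form of Lemma \ref{rank}(1). Its point is that the threshold drops only by a constant factor.

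\begin{lem}\label{tight}
For every $\delta>0$ there is $K=K(\delta,n)$ with the following property. Suppose that $\|B_i\|\le1$, that $\xi$ is bounded, and that $\|L\xi\|^2\le\theta/K$, where $\theta>0$. Then $\rho=\E(\xi\xi^*)$ satisfies
\[
\rk_{\theta/K}\rho\ge(1-\delta)\rk_\theta\Big(\sum_iB_i\rho B_i^*\Big).
\]
\end{lem}

\begin{proof}
Let $\sigma=\sum B_i\rho B_i^*$, $e=1_{(\theta/K,\infty)}(\rho)$ and $f=1_{(\theta,\infty)}(\sigma)$. We may assume that $\Tr e<\Tr f$. Put
\[
\tilde B_i=f\sigma^{-1/2}B_i\rho^{1/2}e,\qquad\tilde L=\sum\tilde B_i\otimes y_i,\qquad\tilde\xi=e\rho^{-1/2}\xi.
\]
Then $\E(\tilde\xi\tilde\xi^*)=e$, and $f/2\le\sum\tilde B_i\tilde B_i^*\le f$ once $K\ge2(n+1)$. Also
\[
\tilde L\tilde\xi=f\sigma^{-1/2}\big(L\xi-L(1-e)\xi\big).
\]
Since $(1-e)\rho\le\theta/K$, this gives $\|\tilde L\tilde\xi\|_2^2\le CK^{-1}\Tr f$.

Let $q$ be given by Lemma \ref{orth} for $\tilde L$. It commutes with $f$, and $\Tr(fq)\ge\Tr f-\Tr e$ because $\rk\tilde L\le\Tr e$. Therefore
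\[
\frac{(\Tr f-\Tr e)^2}{2\Tr f}\le\frac12\Tr\big(f\E(q)^2\big)\le\sum_i\|\E(q)\tilde B_i\tilde\xi\|_2^2\le C\Big(\frac kK+\frac1k\Big)\Tr f.
\]
Take $K=k^2$ with $k$ large.
\end{proof}

\section{Positivity of the Novikov--Shubin Invariants}\label{sec:main}

We now state the expansion theorem and deduce Theorem \ref{main} from it. Its proof is left to Section \ref{sec:proof}.

From here on, $L=\sum B_i\otimes y_i$ is an invertible pencil with $B_i\in M_d(D)$, and $\E$ takes values in $\fM$. Invertibility implies that $\dim\sum B_iW\ge\dim W$ for every right $D$-subspace $W\subset D^d$. We call $L$ \emph{simple} if the inequality is strict whenever $0\ne W\ne D^d$.

The following lemma uses the cyclic algebra argument of \cite{IQS}.

\begin{lem}\label{point}
There is a point $Y$ at which $L(Y)$ is invertible.
\end{lem}

\begin{proof}
Let $G=(1+\sum B_i^*B_i)^{-1/2}$. For independent GUE or Haar unitary matrices $Y$ of size $k$, the operators $L(Y)G$ converge almost surely to $LG$ in $*$-moments. So $\dim\ker L(Y)=o(k)$.

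Let $S$ be the Noetherian domain obtained from $D$ by adjoining central indeterminates $c_{jab}$ and two elements $s,t$ that commute with $D$ and satisfy $st=e^{2\pi i/k}ts$. It is finite and free over $S_0=D[c,s^k,t^k]$. So every non-zero element of $S$ has a non-zero left multiple in $S_0$. Specialize the $c_{jab}$ to generic complex numbers, and $s,t$ to generic multiples of the clock and shift matrices. Any given non-zero element of $S$ then becomes invertible in $M_k(D)$. The elements $\hat Y_j=\sum_{0\le a,b<k}c_{jab}s^at^b$ become a generic point $Y$.

If $L(\hat Y)$ had a non-zero kernel vector in $S^d$, then $\dim\ker L(Y)\ge k$ for generic $Y$. This is false for large $k$. So $L(\hat Y)$ is invertible over the Ore field of $S$, and its generic specialization is invertible.
\end{proof}

Fix such a $Y$, of size $k_0$, and let $s=dk_0$. Let $\cE=\cE(L)\subset M_s(D)$ be the complex algebra generated by the matrices
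\[
x=L(Y)^{-1}(B_i\otimes e_{ab}),\qquad0\le i\le n,\quad1\le a,b\le k_0.
\]
The linear span of these generators contains $1$, and
\begin{equation}\label{blowup}
\sum_xx(W\otimes\C^{k_0})=L(Y)^{-1}\Big(\big(\textstyle\sum_iB_iW\big)\otimes\C^{k_0}\Big).
\end{equation}

If $L$ is simple, then $\cE$ is \emph{irreducible}: it leaves invariant no right $D$-subspace of $D^s$ other than $0$ and $D^s$. Indeed, let $V$ be invariant, and let $W\subset D^d$ be spanned by the components of its vectors. Then $\sum_xxV$ is the right side of \eqref{blowup}, so
\[
\dim V\ge k_0\dim\sum B_iW\ge k_0\dim W\ge\dim V,
\]
and simplicity applies. It follows from irreducibility that
\begin{equation}\label{ideal}
IW=D^s\quad\text{for every non-zero ideal $I\subset\cE$ and non-zero subspace $W\subset D^s$,}
\end{equation}
since $IW$ and the common kernel of $I$ are both invariant.

\begin{thm}\label{expand}
Suppose that $L$ is simple and that $\cE(L)$ satisfies no polynomial identity. Then there are $\epsilon>0$ and rectangular matrices $F_0,F_1,A_0,\dots,A_n$ over $\fM$, all contractions, such that
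\begin{enumerate}
\item $A_iF_0=F_1B_i$ for all $i$, and $F_0$ has a tame left inverse;
\item every projection $e$ under the range projection of $F_0$ with $\Tr e\le d-\frac14$ satisfies
\[
\rk_\epsilon\Big(\sum_iA_ieA_i^*\Big)\ge(1+\epsilon)\Tr e.
\]
\end{enumerate}
\end{thm}

The change of norm $F_0$ cannot be omitted. For example, the coefficients $(1,z_1,z_2z_1)$ almost preserve the spectral subspaces of a semicircular variable $z_1$ near zero.

\begin{lem}\label{nonpi}
Suppose that $L$ is simple and that neither $\cE(L)$ nor $\cE(L^*)$ satisfies a polynomial identity. Then $L^{-1}$ is tame.
\end{lem}

Here $L^*$ is a pencil in the standard family $y^*$. Taking orthogonal complements in $D^d$ shows that it is simple.

\begin{proof}
We first find a constant $C_0$ such that, for $0<r\le\frac12$ and every contraction $\xi\in M_d(\fM\vt W^*(y))$,
\begin{equation}\label{spread}
\|\xi\|_2\ge r\ \text{ and }\ \|L\xi\|\le r^{C_0}\quad\Longrightarrow\quad\rk_{r^{C_0}}\E(\xi\xi^*)>d-\tfrac14.
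\end{equation}
Let $H$ be a tame left inverse of $F_0$. Put $\xi'=F_0\xi$ and $\rho=\E(\xi'\xi'^*)$. Since $\|\xi\|_2^2\le t^2\|\xi'\|_2^2+\rk_tH$ for all $t$, we have $\Tr\rho\ge r^C$. Also $\rho\le1$ and $\rk\rho\le d$. So $\rk_{\theta_0}\rho\ge\theta_0$, where $\theta_0$ is a fixed power of $r$.

By Theorem \ref{expand}(1), $\|(\sum A_i\otimes y_i)\xi'\|\le\|L\xi\|$. Apply Theorem \ref{expand}(2) to $e=1_{(\theta,\infty)}(\rho)$, noting that $\rho\ge\theta e$. Then apply Lemma \ref{tight} with a small $\delta$. We obtain
\[
\rk_{\epsilon\theta/K}\rho\ge(1+\epsilon/2)\rk_\theta\rho
\]
as long as $\rk_\theta\rho\le d-\frac14$ and $\|L\xi\|^2\le\epsilon\theta/K$. Starting at $\theta_0$, the rank exceeds $d-\frac14$ after $O(\log(1/r))$ steps. During these steps $\theta$ stays above a fixed power of $r$. As $\rho=F_0\E(\xi\xi^*)F_0^*$, this proves \eqref{spread}. The same statement holds for $L^*$.

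Let $G=(1+\sum B_i^*B_i)^{-1/2}$, a contraction with a tame inverse. Put
\[
p=1_{[0,\eta]}(|LG|),\qquad p'=1_{[0,\eta]}(|GL^*|),\qquad r=\Tr p=\Tr p'.
\]
For small $\eta$ we have $r\le\frac12$. Suppose that $\eta\le r^{C_1}$. We will reach a contradiction when $C_1$ is a large constant.

The contraction $\xi=Gp$ satisfies $\|\xi\|_2\ge r^C$ and $\|L\xi\|\le\eta$. Moreover, $\rk_{t\eta}(L^*p')\le\rk_tG^{-1}\le r/2$ for $t=r^{-C}$. So $p'$ has a subprojection $p''$ with $\Tr p''\ge r/2$ and $\|L^*p''\|\le\eta r^{-C}$. Apply \eqref{spread} to $Gp$ and to $p''$. This gives a power $\theta$ of $r$, with exponent independent of $C_1$, such that $\rk_\theta\E(p)$ and $\rk_\theta\E(p')$ exceed $d-\frac14$.

Apply Lemma \ref{orth} to $LG$ with $k=\lfloor1/\eta\rfloor$. Then $\E(q)\ge\E(p')/2$. So both $e=1_{(\theta,\infty)}(\E(p))$ and $f=1_{(\theta/2,\infty)}(\E(q))$ have trace greater than $d-\frac14$, and
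\[
\tfrac14\theta^3\|fB_iGe\|_2^2\le\|\E(q)B_iGp\|_2^2\le C\eta.
\]
Some $B_i$ is non-zero and so has rank at least one. Fix $\epsilon_0>0$ with $\rk_{\epsilon_0}(B_iG)\ge\frac34$. Then $\rk_{\epsilon_0}(fB_iGe)\ge\frac14$, and so $\theta^3\le C\eta$. This is impossible for large $C_1$.

Thus $r\le\eta^{1/C_1}$ for all small $\eta$, and $L^{-1}=G(LG)^{-1}$ is tame.
\end{proof}

\begin{lem}\label{pi}
If $L$ is simple and $\cE(L)$ satisfies a polynomial identity, then $L^{-1}$ is tame.
\end{lem}

\begin{proof}
By \eqref{ideal}, $\cE$ is prime. By Schur's lemma its non-zero central elements are invertible, so its centre has a field of fractions $F\subset M_s(D)$. Posner's theorem \cite[13.6.5]{MR} shows that $\cE F$ is finite-dimensional over $F$. Choose a basis containing $1$. Its structure constants and the coordinates of the generators of $\cE$ generate $F$, so $F$ is a finitely generated field.

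The transcendence degree of $F$ is at most one, by an argument of Resco \cite{Re}. The ring $D\otimes F$ is a universal localization of $F\langle z\rangle$, so $M_s(D)\otimes F$ has global dimension at most one \cite{BD}. This ring is free on both sides over $F\otimes F$. The latter is a regular Noetherian ring whose global dimension is the transcendence degree of $F$. A finite global dimension cannot drop under such a free extension \cite[7.2.6]{MR}, which proves the assertion.

Thus $\cE F$ is finite-dimensional over a central subfield $F'$, where $F'=\C$ or $F'=\C(t)$. In the second case $t\in M_s(D)$ has no eigenvalues. Let $v=(1,v_2,\dots,v_l)$ be a basis over $F'$. Define $\psi:\cE F\to M_l(F')$ by $av=v\psi(a)$. Put
\[
a_i=L(Y)^{-1}(B_i\otimes1),\qquad L_1=\sum a_i\otimes y_i,\qquad L_2=\sum\psi(a_i)\otimes y_i.
\]
The matrix $\sum a_i\otimes Y_i$ is invertible over $D$, and hence in the finite-dimensional algebra $M_{k_0}(\cE F)$. So $\sum\psi(a_i)\otimes Y_i$ is invertible over $F'$. By Lemma \ref{rank}(2), $L_2$ is invertible after $t$, if present, is replaced by a generic complex number.

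Clearing denominators and applying Corollary \ref{curve}, or (F3) if $F'=\C$, we see that $L_2$ has a tame inverse. Finally, $L_1^{-1}v=vL_2^{-1}$ and $v_1=1$. So $L_1^{-1}$ is tame, and therefore so is $L^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{nonpi} and \ref{pi}, the latter applied to $L$ or to $L^*$, every simple pencil has a tame inverse. If $L$ is not simple, choose a proper non-zero $W$ with $\dim\sum B_iW=\dim W$. In bases adapted to these two subspaces, $L$ is block triangular with smaller invertible diagonal blocks. The changes of basis are tame. By induction on $d$, every invertible pencil over $D$ has a tame inverse. Together with (F1) this proves (3). It also shows that every invertible matrix over $\mathcal{A}\otimes\mathcal{B}$ has a tame inverse.

By (1), adding a row or a column to a matrix over $\mathcal{A}\otimes\mathcal{B}$ raises its rank by $0$ or $1$. So a non-zero $T$ has an invertible square submatrix $T_0$ with $\rk T_0=\rk T$. Since $\rk_\epsilon T\ge\rk_\epsilon T_0$, we get $\Tr1_{(0,\epsilon]}(|T|)\le\Tr1_{(0,\epsilon]}(|T_0|)$. This proves (2).

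For (4), apply (2) to each $T-\lambda$. Let $\mu_c$ be the non-atomic part of the spectral measure. Then $\mathbb{R}$ is the union, over $j\in\mathbb{N}$, of the sets of $\lambda$ for which $\mu_c[\lambda-\epsilon,\lambda+\epsilon]\le j\epsilon^{1/j}$ for all $\epsilon>0$. Within each of these sets, subsets of Hausdorff dimension zero are $\mu_c$-null.
\end{proof}

\section{Proof of Theorem \ref{expand}}\label{sec:proof}

Throughout this section, $\cE\subset M_s(D)$ is irreducible and satisfies no polynomial identity. We first show that varying $z$ changes the representation of $\cE$ by more than a similarity. This excludes large almost invariant subspaces by way of free entropy dimension, and small ones by way of a dimension count.

Let $\partial_j:D\to D\otimes D$ be the derivations with $\partial_jz_i=\delta_{ij}1\otimes1$. For $e\in\cE$, we write $\partial_je$ as a finite sum of terms $\alpha\otimes\beta$, with $\alpha$ a column and $\beta$ a row. Then
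\begin{equation}\label{inner}
\sum_j\sum(\alpha z_j\otimes\beta-\alpha\otimes z_j\beta)=e\otimes1-1\otimes e.
\end{equation}
Write each generator as $x=u_xP_x^{-1}v_x$. Let $\Omega_k$ be the Zariski open set of points of size $k$ at which all the $P_x$ are invertible. Each $Z\in\Omega_k$ makes $H_Z=\C^{sk}$ an $\cE$-module. For $Z'\in\Omega_{k'}$ and $W\in M_{k\times k'}(\C)^m$, the formula
\[
\kappa_W(e)=\sum_j\sum\alpha(Z)W_j\beta(Z')
\]
defines a derivation $\cE\to\operatorname{Hom}_\C(H_{Z'},H_Z)$.

Call $(Z,Z')$ \emph{good} if $\operatorname{Hom}_\cE(H_{Z'},H_Z)=0$ and some $\kappa_W$ is not inner. This is a Zariski open condition. It persists when either point is replaced by a direct sum of copies of itself.

\begin{lem}\label{good}
There are a good pair $(Z,Z')$ and an element $a\in\cE$, invertible in $M_s(D)$, such that $a(Z)=0$ and $a(Z')$ is invertible. Moreover, the commutant of $\cE$ in $M_s(D)$ is $\C$.
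\end{lem}

\begin{proof}
Every non-zero ideal $I$ contains an invertible matrix. To see this, take $a\in I$ of maximal rank. If $\ker a\neq0$, then \eqref{ideal} gives $b\in I$ with $b\ker a\not\subset\operatorname{im}a$. But then $a+\lambda b$ has larger rank for generic $\lambda\in\C$.

Apply this to the ideal generated by the values of the standard polynomial of degree $2l$. We obtain an invertible $a_l$ that annihilates all $\cE$-modules of dimension at most $l$. At generic points $Z$ of sufficiently divisible size, $a_l(Z)$ is invertible. At such points $H_Z$ has no non-zero submodule or quotient of dimension at most $l$.

Fix $Z_1\in\Omega_{k_1}$. Choose a multiple $k$ of $k_1$ such that $a_{sk_1}$ is generically invertible on $\Omega_k$. Then choose a multiple $k'$ of $k$ such that $a=a_{sk}$ is generically invertible on $\Omega_{k'}$. Consider the closed set
\[
\Sigma=\{(Z,Z')\in\Omega_k\times\Omega_{k'}:\operatorname{Hom}_\cE(H_{Z'},H_Z)\ne0\}.
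\]
It lies over a proper closed subset of $\Omega_{k'}$.

Suppose that $\Sigma$ contains a fibre $\Omega_k\times\{Z'\}$. As $\Omega_k$ is irreducible, one composition factor of $H_{Z'}$ then embeds in $H_Z$ for every $Z\in\Omega_k$. Taking $Z$ to be a multiple of $Z_1$ shows that this factor has dimension at most $sk_1$. This contradicts the choice of $k$. Hence $\Sigma$ has codimension at least two.

Suppose that no pair in $\Omega_k\times\Omega_{k'}$ is good. Off $\Sigma$ there is then a unique $T_W$ with $\kappa_W(e)=e(Z)T_W-T_We(Z')$ for all $e$. It is linear in $W$ and regular in $(Z,Z')$, so it extends across $\Sigma$ by Hartogs' theorem. For $X\in M_{k\times k'}(\C)$ and $W_j=Z_jX-XZ_j'$, identity \eqref{inner} gives $T_W=1_s\otimes X$. By continuity this holds everywhere. Now let $Z'$ be a multiple of $Z$, and let $X$ be a coordinate projection. Then $W=0$ but $T_W\ne0$, a contradiction. So generic pairs are good, and the first assertion follows.

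Suppose that a non-scalar $t\in M_s(D)$ commutes with $\cE$. By Schur's lemma, $t$ has no eigenvalues. Replace $Z$, and then $Z'$, by generic points of sufficiently divisible sizes. By (F2) we get a good pair at which $t(Z)$ and $t(Z')$ are defined and have disjoint spectra. Subtracting an inner derivation from $\kappa_W$, we may arrange that it vanishes at $t$. Then $te=et$ gives $t(Z)\kappa_W(e)=\kappa_W(e)t(Z')$, so $\kappa_W(e)=0$ for all $e$. This contradicts goodness.
\end{proof}

Fix $Z$, $Z'$ and $a$ as in Lemma \ref{good}. Let $\Lambda=\cU(\fM\vt\fM^\op)$, with the bimodule structure $\alpha\xi\beta=(\alpha\otimes\beta^\op)\xi$. Then $M_s(\Lambda)$ is an $\cE$-bimodule, and both actions commute with right multiplication by $\Lambda$. Write $\ad_eT=eT-Te$.

We may evaluate the left and right variables separately at matrix points. The map $\ad_a$ is invertible at $(Z,Z')$. By Lemma \ref{rank}(2), it is therefore invertible at $(Z,z)$, at $(z,Z')$ and at $(z,z)$. Define derivations
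\[
\nabla_j(e)=\partial_je-\ad_e\ad_a^{-1}(\partial_ja).
\]

\begin{lem}\label{full}
\begin{enumerate}
\item There is $b\in\cE$ with $b(Z)=0$ such that, for some $j$, the element $w_j=\partial_jb-(\partial_ja)a^{-1}b$ is non-zero at $(Z,z)$.
\item The elements $e'\nabla_j(e)e''$, with $e,e',e''\in\cE$ and $1\le j\le m$, span $M_s(\Lambda)$ as a right $\Lambda$-module.
\end{enumerate}
\end{lem}

\begin{proof}
As $(Z,Z')$ is good, some $\nabla_j(e)$ is non-zero there. Put $b=ea$. Since $\nabla_j(a)=0$, the element $\nabla_j(b)=\nabla_j(e)a$ is non-zero at $(Z,Z')$, and hence at $(Z,z)$. At $(Z,z)$ it equals $w_j$, because $a(Z)=b(Z)=0$. This proves (1).

The elements in (2), evaluated at the three other pairs, determine
\[
\cS(Z,z)\subset H_Z\otimes D^{1\times s},\qquad\cS(Z,Z')\subset H_Z\otimes H_{Z'}^*,\qquad\cS(z,Z')\subset D^s\otimes H_{Z'}^*.
\]
These are a left $D$-subspace, a complex subspace and a right $D$-subspace respectively, and each is invariant under both actions of $\cE$.

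By irreducibility and Lemma \ref{good}, $D^{1\times s}$ is a simple $(D,\cE)$-bimodule with endomorphism ring $\C$. So the non-zero space $\cS(Z,z)$ contains $v\otimes D^{1\times s}$ for some $v\ne0$. This inclusion amounts to finitely many rational identities. After replacing $Z'$ by a generic point of sufficiently divisible size, we therefore have $\cS(Z,Z')\supset v\otimes H_{Z'}^*$.

For the same reason as before, $\cS(z,Z')=D^s\otimes S'$ for a subspace $S'\subset H_{Z'}^*$. Evaluating at $Z$ gives $\cS(Z,Z')\subset H_Z\otimes S'$, so $S'=H_{Z'}^*$. Thus the elements in (2) have full rank at $(z,Z')$. By Lemma \ref{rank}(2), they have full rank at $(z,z)$.
\end{proof}

We can now exclude large subspaces. Let $\omega$ be a free ultrafilter on $\mathbb{N}$. We use Jung's rank theorem \cite{Ju}; see also \cite{CoS}. It says that if a finite self-adjoint tuple generating $\fN$ satisfies finitely many polynomial relations, then its free entropy dimension $\delta_0$ is at most the dimension of the kernel of their Jacobian over $\fN\vt\fN^\op$.

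\begin{lem}\label{large}
Let $V\subset\cU(\fM^\omega)^d$ be a finitely generated submodule such that $\dim\sum B_iV\le\dim V$. Then $\dim V\in\{0,d\}$.
\end{lem}

\begin{proof}
By \eqref{blowup}, the projection $p\in M_s(\fM^\omega)$ onto $V\otimes\C^{k_0}$ satisfies $(1-p)ep=0$ for all $e\in\cE$. To express this by polynomial relations, introduce the bounded matrices
\[
g=\Big(1+\sum_x|P_x^{-1}v_xp|^2\Big)^{-1},\qquad h_x=P_x^{-1}v_xpg.
\]
They satisfy
\[
p=p^*=p^2,\qquad g=g^*=g^2+\sum h_x^*h_x,\qquad P_xh_x=v_xpg,\qquad(1-p)u_xh_x=0.
\]
Add the adjoint relations, and those saying that the $z_j$ are self-adjoint or unitary.

Consider the tuple of real and imaginary parts of the $z_j$ and of the entries of $p$, $g$ and the $h_x$. Let $\fN$ be the von Neumann algebra it generates. The moments of this tuple can be approximated by replacing those entries with $*$-polynomials in $z$. So every sufficiently accurate microstate for $z$ extends to a microstate of prescribed accuracy for the whole tuple. By the covering formula for $\delta_0$ (see \cite{Ju}), the tuple has $\delta_0\ge\delta_0(z)=m$.

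Enlarge $\Lambda$ to $\cU(\fN\vt\fN^\op)$. An element $\delta$ of the kernel of the Jacobian is a solution $\hat c=c+\delta c$ of the relations in the ring $\cU(\fN)\oplus\Lambda$, in which $\Lambda$ is an ideal of square zero. In this ring $\hat g$ and the $\hat P_x$ are invertible. So the relations determine $\hat g$ and the $\hat h_x$ from $\hat z$ and $\hat p$. They also imply that $(1-\hat p)\hat e\hat p=0$ for $e\in\cE$, where $\hat e=e+\sum_j(\partial_je)\delta z_j$. With
\[
\mathcal{P}=\{T\in M_s(\Lambda):(1-p)Tp=0\},
\]
this gives
\begin{equation}\label{parabolic}
\sum_j(\partial_je)\delta z_j+\ad_e(\delta p)\in\mathcal{P}\qquad(e\in\cE).
\end{equation}
The module $\mathcal{P}$ is invariant under both actions of $\cE$. The invertible map $\ad_a$ maps it onto itself, by equality of dimensions.

If all $\delta z_j=0$, then \eqref{parabolic} with $e=a$ gives $(1-p)(\delta p)p=0$. The adjoint relations give $p(\delta p)(1-p)=0$. Since $\hat p^2=\hat p$, it follows that $\delta p=0$, and so $\delta=0$. Thus $\delta\mapsto(\delta z_j)_j$ is injective. Its domain has dimension at least $m$ by the rank theorem, so it maps onto $\Lambda^m$.

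For any $\delta$, \eqref{parabolic} with $e=a$ shows that $\delta p+\sum_j\ad_a^{-1}(\partial_ja)\delta z_j\in\mathcal{P}$. Substituting back gives $\sum_j\nabla_j(e)\delta z_j\in\mathcal{P}$. Hence every $\nabla_j(e)$ lies in $\mathcal{P}$. By Lemma \ref{full}(2), $\mathcal{P}=M_s(\Lambda)$, and so $p\in\{0,1\}$.
\end{proof}

We turn to small subspaces. Let $\fN$ be arbitrary, and put $\cU=\cU(\fN)$. This ring is von Neumann regular, so all its modules are flat. For a $(\C\langle z\rangle,\cU)$-bimodule $\cM$, set
\[
\widehat\cM=\cM\otimes_\cU\cU(\fN\vt\fM^\op).
\]
It has a left action of $\C\langle z\rangle$ on the first factor. It also has a commuting right action of $D$, in which $\lambda$ acts by left multiplication with $1\otimes\lambda^\op$ on the second factor. We regard $D\otimes_\C\cM$ as a subspace of $\widehat\cM$ through $\lambda\otimes v\mapsto v\otimes\lambda^\op$.

\begin{defn}
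The bimodule $\cM$ is \emph{acyclic} if the map
\[
\zeta:\widehat\cM^m\to\widehat\cM,\qquad\zeta(g_1,\dots,g_m)=\sum_j(g_jz_j-z_jg_j),
\]
is injective. A family of maps $B_i$ between two $\cU$-modules is \emph{$c$-expanding} if $\dim\sum B_iV\ge(1+c)\dim V$ for all submodules $V$ of the domain.
\end{defn}

It is enough to test expansion on finitely generated $V$. By additivity of dimension, a family is $c$-expanding if it is so on an invariant pair of submodules and on the pair of quotients.

\begin{lem}\label{exact}
There is a rational $c>0$ such that, for every $\fN$ and every acyclic $(D,\cU)$-bimodule $\cM$, the $B_i$ are $2c$-expanding on $\cM^d$.
\end{lem}

\begin{proof}
Factor out the largest zero-dimensional submodule of $\cM$. This changes no dimensions and makes all finitely generated submodules projective \cite[Chapter 8]{Lu1}. The kernel of $\zeta$ then has dimension zero, so it still vanishes.

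By \eqref{blowup}, it suffices to prove that $\dim V\le C\Delta$ for finitely generated $V\subset\cM^s$, where
\[
\Delta=\dim\sum_xxV-\dim V.
\]
For each $e\in\cE$ we have $\dim((V+eV)/V)\le C_e\Delta$. So the submodules
\[
V'=\{v\in V:av,bv\in V\},\qquad V''=\{v\in V':bv\in aV'\}
\]
have codimension at most $C\Delta$ in $V$.

Let $\gamma,\gamma'\in M_s(\widehat\cM)$ have their columns in $\widehat{V'}$. Write $(\alpha\otimes\beta)\circ\gamma=\beta\gamma\alpha\in\widehat\cM$, and define
\[
\Psi(\gamma,\gamma')=\gamma a-a\gamma+\gamma'b-b\gamma',\qquad\Theta(\gamma,\gamma')=(\partial_ja\circ\gamma+\partial_jb\circ\gamma')_{j=1}^m.
\]
The columns of $\Psi(\gamma,\gamma')$ lie in $\widehat V$. By \eqref{inner}, $\zeta\Theta(\gamma,\gamma')$ is the sum of the diagonal entries of $\Psi(\gamma,\gamma')$. Acyclicity gives $\ker\Psi\subset\ker\Theta$. So the joint map $(\Psi,\Theta)$ has rank at most $s\dim V$.

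Now replace the variables acting on the right by the point $Z$, and divide ranks by its size. By Lemma \ref{rank}(2), the joint map still has rank at most $s\dim V$. At $Z$ we have $\Psi(\gamma,\gamma')=-a\gamma-b\gamma'$, which has rank at least $s\dim V'$. So at $Z$ the restriction of $\Theta$ to $\ker\Psi$ has rank at most $C\Delta$.

This kernel contains $(-a^{-1}b\gamma',\gamma')$ whenever the columns of $\gamma'$ come from $V''$. On such a pair, $\Theta$ takes the value $(w_j\circ\gamma')_j$. Expand the left tensor factor of $w_j(Z,z)$ in matrix units. By Lemma \ref{full}(1), some coefficient is a non-zero row $\beta\in D^{1\times s}$, and we have shown that $\dim\beta V''\le C\Delta$.

It follows that $\dim\beta eV\le C_e\Delta$ for every $e\in\cE$. By irreducibility, finitely many of the rows $\beta e$ span $D^{1\times s}$. They are jointly injective on $\cM^s$, so $\dim V\le C\Delta$.
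\end{proof}

The limits of small subspaces will be modules over $\C\langle z\rangle$ on which $D$ does not act. We therefore need a substitute for $\cM^d$. Apply Lemma \ref{exact} with $\fN=\C$ and $\cM=D$. This is permitted because the standard resolution \cite{BD}
\begin{equation}\label{resolution}
0\longrightarrow(D\otimes D)^m\overset{\zeta}{\longrightarrow}D\otimes D\longrightarrow D\longrightarrow0
\end{equation}
splits on either side, which shows that $D$ is acyclic. Thus the $B_i$ are $2c$-expanding on complex subspaces of $D^d$.

Write each entry of each $B_i$ as $uP^{-1}v$. Let $\mathcal{C}\subset D$ be the complex span of $1$ and the entries of all the rows $uP^{-1}$. Consider the pairs of finite-dimensional complex subspaces of $D^d$ that satisfy
\[
\cT_0\supset\C^d,\qquad\cT_1\supset\mathcal{C}^d+\sum_iB_i\cT_0.
\]
Fix such a pair minimizing $\dim\cT_1-(1+c)\dim\cT_0$. A minimum exists since this quantity is at least $c\dim\cT_0$. By minimality, the maps $B_i:D^d/\cT_0\to D^d/\cT_1$ are $c$-expanding.

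For $t=0,1$, let $\mathcal{R}_t=\{(\lambda_j)\in\cT_t^m:\sum\lambda_jz_j\in\cT_t\}$. Then $\zeta$ restricts to
\[
R_t:\mathcal{R}_t\otimes\cM\to\cT_t\otimes\cM,\qquad(\lambda_j)\otimes v\mapsto\sum_j(\lambda_jz_j\otimes v-\lambda_j\otimes z_jv).
\]
In bases, $R_t$ is a matrix of affine functions of $z$ that does not depend on $\cM$. The restrictions $b_i:\cT_0\to\cT_1$ of the $B_i$ are scalar matrices, and they map the range of $R_0$ into that of $R_1$.

\begin{lem}\label{model}
For every $\fN$ and every acyclic $(\C\langle z\rangle,\cU)$-bimodule $\cM$, the maps $R_0$ and $R_1$ are injective, and the maps $b_i:\operatorname{coker}R_0\to\operatorname{coker}R_1$ are $c$-expanding.
\end{lem}

\begin{proof}
Injectivity is immediate. Put $\mathcal{Q}_t=(D^d\otimes\cM)/\zeta(\cT_t\otimes\cM^m)$. By the definition of $\mathcal{R}_t$, the natural map $\operatorname{coker}R_t\to\mathcal{Q}_t$ is injective. So it suffices to show that the $B_i$, acting on the factor $D^d$, are $c$-expanding from $\mathcal{Q}_0$ to $\mathcal{Q}_1$. With $\cM'=D\otimes_{\C\langle z\rangle}\cM$, acyclicity gives exact sequences
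\[
0\longrightarrow(D^d/\cT_t)\otimes\cM^m\overset{\zeta}{\longrightarrow}\mathcal{Q}_t\longrightarrow\cM'^d\longrightarrow0
\]
that are compatible with the $B_i$. We treat the two ends.

For the right end, by Lemma \ref{exact} we need only check that $\cM'$ is acyclic. There are two flat resolutions of $\cM'$ over $D\otimes\cU^\op$, namely
\[
D\otimes\cM^m\overset{\zeta}{\longrightarrow}D\otimes\cM\qquad\text{and}\qquad D\otimes\cM'^m\overset{\zeta}{\longrightarrow}D\otimes\cM'.
\]
The first is a resolution by acyclicity of $\cM$, and the second by \eqref{resolution}. Tensor each with $\cU(\fN\vt\fM^\op)$. The kernels of $\zeta$ on $\widehat\cM^m$ and on $\widehat{\cM'}{}^m$ are then the same $\operatorname{Tor}_1$ group. So both vanish.

For the left end, write $1+c=p/q$ and let $Q\subset D^d/\cT_0$ be finite-dimensional. The maps
\[
B_i\otimes e_{ab}:Q\otimes\C^p\to(D^d/\cT_1)\otimes\C^q
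\]
jointly decrease the dimension of no subspace. By Lemma \ref{rank}(1), the pencil with these coefficients in an auxiliary standard family is injective. By (F2) it is injective at some point. Thus there are scalar matrices $\Gamma_i$ of size $ql\times pl$ such that $\sum B_i\otimes\Gamma_i$ is injective on $Q\otimes\C^{pl}$. For any submodule $V\subset Q\otimes\cM^m$, this map embeds $V^{pl}$ in $(\sum B_iV)^{ql}$, which is the required inequality.
\end{proof}

It remains to show that small subspaces of $\fM$ give acyclic limits. The next lemma is a metric version of the dimension count for subrepresentations of a general quiver representation \cite{Sc}.

\begin{lem}\label{net}
For every $\delta>0$ there are $\kappa,\epsilon>0$ with the following property. Let $e\in\fM$ be a projection with $\tau(e)\le\kappa$. Let $r_1,\dots,r_m$ be rows with entries in $e\fM$ such that $f=\sum r_j^*r_j$ is a projection and $\|(1-e)\sum z_jr_j\|\le\epsilon$. Then $\Tr f\le(1+\delta)\tau(e)$.
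\end{lem}

\begin{proof}
Suppose that $\Tr f>(1+\delta)\tau(e)$. Let $Z_j$ be independent GUE or Haar unitary matrices of size $N$, according to the type of $z$. Approximate $e$ and the $r_j$ by $*$-polynomials in $z$, evaluate them at $Z$, and use functional calculus. With probability tending to one, we have $\|Z_j\|\le3$ and there are isometries $v:\C^k\to\C^N$ and $(s_j):\C^l\to(\C^k)^m$ such that
\begin{equation}\label{event}
\Big\|(1-vv^*)\sum_jZ_jvs_j\Big\|_{HS}\le2\epsilon\sqrt l.
\end{equation}
Here $k/N\to\tau(e)$ and $l/N\to\Tr f$, so $(1+\delta)k\le l\le mk$ for large $N$.

Let $G_j$ be independent $N\times k$ complex Gaussian matrices with entries of variance $1/N$. Fix $v$, and fix $(s_j)$ with singular values in $[\frac12,2]$. The Gaussian density bound gives
\[
\mathbb{P}\Big(\Big\|(1-vv^*)\sum_jG_js_j\Big\|_{HS}\le C\epsilon\sqrt l\Big)\le(C\epsilon)^{2(N-k)l}.
\]
In the GUE case, $(1-vv^*)Z_jv$ has the law of $(1-vv^*)G_j$. In the unitary case, $Z_jv$ has the law of $G_j|G_j|^{-1}$, and this polar part is independent of $|G_j|$. For small $\kappa$, all the $|G_j|$ have spectrum in $[\frac12,2]$ with probability at least $\frac12$. So at the cost of a factor $2$ we can absorb $|G_j|^{-1}$ into $s_j$.

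In operator norm there are $\epsilon$-nets for $v$ and $(s_j)$ of sizes at most $(C/\epsilon)^{2Nk}$ and $(C/\epsilon)^{2mkl}$. Thus the probability of the event described in \eqref{event} is at most
\[
C^{Nk}\epsilon^{2[(N-k)l-Nk-mkl]}\le(C\epsilon^\delta)^{Nk},
\]
provided $\kappa$ is small in terms of $\delta$ and $m$. Here $C$ depends only on $m$. For small $\epsilon$ this tends to zero, a contradiction.
\end{proof}

Let $f_k\in\fM$ be non-zero projections with $\lim_\omega\tau(f_k)=0$. Let $\fN=\prod_\omega f_k\fM f_k$, with the normalized traces. Let $\mathcal{H}$ be the space of norm bounded sequences $\xi_k\in\fM f_k$, modulo those with $\lim_\omega\|\xi_k\|_2^2/\tau(f_k)=0$. It is an $(\fM,\fN)$-bimodule with $\fN$-valued inner product $\xi^*\xi'$. We call $\cM=\mathcal{H}\otimes_\fN\cU(\fN)$ the \emph{limit module} of $(f_k)$. The columns of a matrix $\xi$ over $\mathcal{H}$ generate a projective $\cU(\fN)$-module of dimension
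\begin{equation}\label{limitdim}
\rk(\xi^*\xi)=\lim_{\theta\downarrow0}\lim_\omega\frac{\rk_\theta\xi_k}{\tau(f_k)}.
\end{equation}

\begin{lem}\label{acyclic}
Every limit module is acyclic.
\end{lem}

\begin{proof}
Suppose that $\zeta$ has a kernel. On a finitely generated submodule, $\zeta$ is a pencil in the standard family $z^\op$. Its coefficients are the $m$ coordinate projections and the map $(v_j)\mapsto-\sum z_jv_j$. By Lemma \ref{rank}(1), there are finitely generated modules $W\subset\cM$ and $V\subset W^m$ such that $\dim V>\dim W$ and $\sum z_jv_j\in W$ for all $(v_j)\in V$.

Let the entries of a row $\xi$ over $\mathcal{H}$ generate $W$. After clearing denominators, $V$ is generated by the columns of $(\xi g_j)_j$, where $g_0,\dots,g_m$ are matrices over $\fN$ with $\sum_{j\ge1}z_j\xi g_j=\xi g_0$. Multiply on the right by a bounded function of the Gram matrix. We may thus arrange that $\sum_{j\ge1}(\xi g_j)^*(\xi g_j)$ is a projection whose trace exceeds $(1+\delta)\dim W$ for some $\delta>0$.

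Choose representing sequences, and put $e_k=1_{(\theta,\infty)}(|\xi_k^*|)$. By \eqref{limitdim}, $\lim_\omega\tau(e_k)/\tau(f_k)\le\dim W$. Also $\|(1-e_k)\xi_k\|\le\theta$. After a subspace of dimension $o(\tau(f_k))$ is discarded, the rows $e_k\xi_kg_{j,k}$ satisfy the hypotheses of Lemma \ref{net} up to errors $O(\theta)$ in norm. Taking the polar part of the column they form makes $f$ an exact projection. For small $\theta$ and $\omega$-almost all $k$, this contradicts Lemma \ref{net}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expand}]
Choose inner products on $\cT_t$ and $\mathcal{R}_t$, and regard $R_t$ as a matrix over $\fM$. It is bounded below. Otherwise there would be columns $v_k$ for which $f_k=v_k^*v_k$ is a non-zero projection, $\tau(f_k)\to0$ and $\|R_tv_k\|\to0$. Then $R_t$ would have a kernel on the limit module of $(f_k)$, contrary to Lemmas \ref{model} and \ref{acyclic}. So we can define the projections
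\[
\pi_t=1-R_t(R_t^*R_t)^{-1}R_t^*.
\]
On any limit module, $\pi_t$ identifies $\operatorname{coker}R_t$ with the range of $\pi_t$. Let $\iota_t:\C^d\to\cT_t$ be the inclusions, and put
\[
F_t=\pi_t\iota_t,\qquad A_i=\pi_1b_i=\pi_1b_i\pi_0.
\]

The multiplication map $\cT_t\otimes\cU(\fM)\to\cU(\fM)^d$ is a matrix over $D$. It annihilates the range of $R_t$ and is a left inverse of $\iota_t$. So it is a tame left inverse of $F_t$.

Let $gv$ be an entry of some $B_i$, where $g=uP^{-1}$. The equation $gP=u$ is a system of relations, affine in $z$, among $1$ and the entries $g_l\in\mathcal{C}$. So in each coordinate of $D^d$, and for every column $\xi$ over $\cU(\fM)$, the range of $R_1$ contains
\[
1\otimes u\xi-\sum_lg_l\otimes(P\xi)_l.
\]
Taking $\xi=P^{-1}v$ shows that it contains $1\otimes gv-gv\otimes1$. Hence $\pi_1(b_i\iota_0-\iota_1B_i)=0$, that is, $A_iF_0=F_1B_i$. After multiplication by suitable positive constants, all these matrices are contractions and (1) holds.

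Suppose that (2) fails for each $\epsilon=1/k$, with a projection $e_k\neq0$. Assume first that $\lim_\omega\Tr e_k>0$. Then $(e_k)$ defines a submodule $F_0V$ over $\cU(\fM^\omega)$ with $0<\dim V\le d-\frac14$. Since $F_0$ and $F_1$ are injective,
\[
\dim\sum B_iV=\dim\sum A_iF_0V\le\dim V.
\]
This contradicts Lemma \ref{large}.

Assume now that $\lim_\omega\Tr e_k=0$. As $\fM$ is a factor, we can write $e_k=v_kv_k^*$, where $v_k$ is a column and $f_k=v_k^*v_k$ is a projection in $\fM$. Over the limit module of $(f_k)$, the column $(v_k)$ generates a submodule $V$ of the range of $\pi_0$. By \eqref{limitdim}, $\dim V=1$ and $\dim\sum A_iV\le1$. This contradicts Lemmas \ref{model} and \ref{acyclic}.
\end{proof}

\end{document}
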